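# The Kontsevich–Duflo theorem for orbifolds and Landau–Ginzburg orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act on a smooth quasi-projective complex variety $X$, preserving a function $W$. We determine the Hochschild cohomology ring of $(X,W,G)$. After the HKR map is corrected by the orbifold Gamma class, the product is restriction to a common fixed locus, multiplication by a Pfaffian, and a Gysin map. This gives a closed formula for the product in every Landau–Ginzburg orbifold with isolated critical points. It also proves the Negron–Schedler conjecture identifying Hochschild and Chen–Ruan cohomology for projective symplectic quotients, and the multiplicativity of the Căldăraru–Huang bigrading.

## 1. Introduction

The Hochschild cohomology of $(X,W,G)$ is built from polyvector fields on the fixed loci $X^g$. The problem is to describe its cup product, the B-model counterpart of the Chen–Ruan product.

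**Previous results.**

* For $G=1$ and $W=0$, the HKR map corrected by $\mathrm{Td}^{1/2}$ is a ring isomorphism (Kontsevich [Ko], Calaque–Van den Bergh [CV]).
* For $W=0$ the additive structure is known [ACH, FPSS]. Negron and Schedler [NS] computed the ring for affine $X$ and its associated graded in general, and showed that the ring can differ from its associated graded. Căldăraru and Huang [CH] describe the orbifold analogue of Kontsevich's theorem as open for at least twenty years. They propose a candidate product for abelian $G$.
* For $X=\mathbb C^n$ and diagonal $G$, He, Li and Li [HLL] computed the product for invertible polynomials. Shklyarov [Sh] expressed it through difference derivatives for any $W$ with isolated critical points. He left open the geometric meaning of this expression and the non-abelian case. Further cases are treated in [BT, BI, Le].

**What is new.** Theorem 2.1 gives the product for all $(X,W,G)$. Its consequences are Corollaries 2.2–2.4. We make no claim about the Gerstenhaber bracket, and we do not compare our formula with the particular operation defined in [CH].

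**Method.** As in [CH], the product is a convolution of distributions over the derived space of maps from a pair of pants. We linearize this space using Hodge theory on a Galois cover of the pants. As in the Kashiwara–Vergne approach to Duflo's theorem [KV, AET], the main point is that the Jacobian of the linearization is a product of boundary terms. We prove this by identifying the Jacobian with a determinant of periods.

We use standard derived algebraic geometry over $\mathbb C$, and the Koszul sign rule throughout.

## 2. Statement of results

### 2.1. Hochschild cohomology

Let $n=\dim X$ and let $t$ be a variable of degree 2. Let $L_g$ be the derived intersection of the diagonal with the graph of $g$. It parametrizes a point $x$ together with a path from $x$ to $gx$. Write $e:L_g\to X$ for the starting point. Integrating $W$ along the path gives a closed function $S_g$ of degree $-1$. Put
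$$HH_g=\operatorname{Hom}^*_{\mathcal O_X[t]}\big((e_*\mathcal O_{L_g}[t],\,d+tS_g),\ \mathcal O_X[t]\big).$$
Twisted differentials are handled by working modulo $t^N$. For large $N$ this does not affect a given degree.

Set $(g_1,g_2,g_3)=(g,h,gh)$ and $P=L_g\times_XL_h$. There are maps $p_i:P\to L_{g_i}$, where $p_3$ is the concatenation $x\to gx\to ghx$. The scheme $P$ parametrizes twisted maps from a pair of pants $\Sigma$. Integration over $\Sigma$ gives a function $W_\Sigma$ of degree $-2$ with
$$dW_\Sigma=p_1^*S_g+p_2^*S_h-p_3^*S_{gh}.$$
This homotopy is canonical because $H_2(\Sigma)=0$. The product is
$$(\alpha\beta)(\varphi)=(\alpha\boxtimes\beta)\big(e^{-tW_\Sigma}\,p_3^*\varphi\big).\tag{1}$$

For $W=0$ and $t=0$, the $G$-invariants of $\bigoplus_gHH_g$ form the ring $HH^*([X/G])$; see [CH, §§2–3].

For affine $X$, the algebra $\mathcal O(L_g)$ is the twisted bar complex with its shuffle product. There $p_3^*$ is deconcatenation, $S_g=\pm[W]$ is primitive, and $W_\Sigma=0$. So (1) is the cup product of curved Hochschild cochains, and inverting $t$ gives the compact-type cohomology of [HLL, Sh]. Those papers let the group act on functions rather than on points. By their twisted commutativity relation, this replaces the ring by its graded opposite and leaves the ring of invariants unchanged.

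### 2.2. Polyvector fields and the Gamma class

For a vector bundle $F$, let $\delta F=\operatorname{Sym}^{\operatorname{rk}F}(F[-1])$ be its graded determinant. For a smooth subvariety $Z\subset X$, let
$$PV_Z=\operatorname{Sym}(T_Z[-1])[t].$$
This algebra acts by contraction on the functions $\operatorname{Sym}(\Omega_Z[1])[t]$ on $T_Z[-1]$. Give it the differential $[t\,dW,-]$. For a graded line bundle $\lambda$, write $HT(Z;\lambda)=\mathbb H^*(Z,PV_Z\otimes\lambda)$. If $N_g$ is the normal bundle of $X^g$, put
$$HT_g=HT(X^g;\delta N_g).$$

There is an equivalence $L_g\simeq T_{X^g}[-1]$ over $X$, under which $S_g=dW$ (see §3.2). Together with Grothendieck duality it gives the additive isomorphism $\mathrm{HKR}:HT_g\to HH_g$.

Applying $g$ and transporting back along the path defines an automorphism $\rho_g$ of $e^*T_X$. Its restriction to $X^g$ is $g$. Near each root of unity $e^{2\pi i\mu}$ with $0<\mu\le1$, define a holomorphic germ $\gamma$ by $\gamma(e^{2\pi is})=\Gamma(s)/\Gamma(\mu)$ for $s$ near $\mu$. Set
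$$\widehat\Gamma_g=\det\gamma(\rho_g)\in H^0(L_g,\mathcal O)=\bigoplus_qH^q(X^g,\Omega^q).$$
Explicitly, write the formal eigenvalues of $\rho_g$ as $e^{2\pi i\mu_j+\nu_j}$, where the $\nu_j$ are the Chern roots of the eigenbundles. Then
$$\widehat\Gamma_g=\prod_j\Gamma(\mu_j+\nu_j/2\pi i)/\Gamma(\mu_j).$$
This is the orbifold Gamma class of [Ir], normalized to have constant term 1. It acts invertibly on $HH_g$.

### 2.3. The product on polyvector fields

Fix $g,h$. Let $K=\langle g,h\rangle$, let $Y$ be a connected component of $X^K$, and put $V=T_X|_Y$. Let $\pi:V\to V^K=T_Y$ be averaging over $K$. Write
$$T_i=V^{g_i},\qquad N_Y=V/V^K,\qquad T^\perp=T_3\cap\ker\pi .$$
Thus $T^\perp$ is the normal bundle of $Y$ in $X^{gh}$.

**Restriction and Gysin maps.** The form $dW|_Y$ vanishes on $\ker\pi$. Hence $\pi$ induces maps of complexes $\iota^*:PV_{X^{g_i}}|_Y\to PV_Y$. Multiplication $PV_Y\otimes\delta T^\perp\to PV_{X^{gh}}|_Y$ is also a map of complexes. Composing it with the Grothendieck trace of $Y\subset X^{gh}$ gives
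$$\iota_*:HT(Y;\delta T^\perp\otimes\delta N_Y)\to HT_{gh}.$$

**The bundle $E$.** Realize $\Sigma$ as the real oriented blow-up of $\mathbb P^1$ at $0,1,\infty$, with boundary circles $\partial_1,\partial_2,\partial_3$. Let $a,b$ be counterclockwise loops around $0,1$, based in the upper half-plane. Then $ab$ runs around $\partial_3$. Let $C\to\mathbb P^1$ be the Galois $K$-cover given by $a\mapsto g$ and $b\mapsto h$. Put
$$E=(H^1(C,\mathbb C)\otimes V)^K=\ker\big(H^1(\Sigma,V)\to H^1(\partial\Sigma,V)\big).$$
To $(w_1,w_2)\in N_g\oplus N_h$ attach the cocycle $c$ with $c(a)=(g-1)w_1$ and $c(b)=(h-1)w_2$. This identifies $E$ with the only cohomology of the complex
$$0\to N_Y\xrightarrow{\ \mathrm{diag}\ }N_g\oplus N_h\longrightarrow T^\perp\to0,\tag{2}$$
whose last map is the $\langle gh\rangle$-average of $c(ab)=c(a)+gc(b)$. Taking determinants gives
$$\tau:\ \delta N_g\otimes\delta N_h\otimes(\delta E)^{-1}\xrightarrow{\ \sim\ }\delta T^\perp\otimes\delta N_Y .$$

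**The Pfaffian.** Let $\mathcal D$ be the bundle of differential operators on $X$ of order at most 2 that kill constants. Consider
$$0\to V\to\mathcal D|_Y\to\operatorname{Sym}^2V\to0 .$$
Its $K$-invariant splittings form an affine bundle over $Y$. The relative de Rham complex of this bundle is a resolution $\mathcal R$ of $\mathcal O_Y$. Over $\mathcal R$ there is a tautological splitting $\nabla^2$. Then $\nabla^2W$ is the covariant Hessian, and $\mathrm{at}=d\nabla^2$ represents the Atiyah class of $T_X$ along $Y$.

Let $A\in H^1(C)\otimes V\otimes E^*[1]$ be the tautological element, of total degree 0. Put
$$A^2=\frac1{|K|}\int_CA\cdot A\ \in\ (\operatorname{Sym}^2V)^K\otimes\operatorname{Sym}^2(E^*[1]),$$
$$Q=-\tfrac12\,(\mathrm{at}+t\,\nabla^2W)(A^2).$$
By invariance, $\mathrm{at}(A^2)$ takes values in $T_Y$. Since $d(\nabla^2W)=dW\circ\mathrm{at}$, the element $Q$ is a cocycle of degree 0 in $\mathcal R\otimes PV_Y\otimes\operatorname{Sym}^2(E^*[1])$. Define
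$$\operatorname{Pf}_{g,h}\in HT^0(Y;(\delta E)^{-1})$$
to be the component of $\exp Q$ of top order in $E^*$. It is 1 if $E=0$, and 0 if $\operatorname{rk}E$ is odd.

### 2.4. Results

**Theorem 2.1.** *For $\alpha\in HT_g$ and $\beta\in HT_h$, put*
$$\alpha\star\beta=\sum_{Y}\iota_*\,\tau\big(\iota^*\alpha\cdot\iota^*\beta\cdot\operatorname{Pf}_{g,h}\big),$$
*where $Y$ runs over the components of $X^g\cap X^h$. Then $\alpha\mapsto\widehat\Gamma_g\cdot\mathrm{HKR}(\alpha)$ is a $G$-equivariant isomorphism of graded $\mathbb C[t]$-algebras*
$$\Big(\bigoplus_gHT_g,\ \star\Big)\xrightarrow{\ \sim\ }\bigoplus_gHH_g .$$

For $G=1$ and $W=0$, this is Kontsevich's theorem with the Gamma class in place of $\mathrm{Td}^{1/2}$.

**Corollary 2.2 (Landau–Ginzburg orbifolds).** *Let $G\subset GL_n(\mathbb C)$ be finite, and let $W$ be an invariant polynomial with isolated critical points. Set $t=1$, so that $HH_g=\operatorname{Jac}(W|_{X^g})\,\xi_g$ for a generator $\xi_g$ of $\delta N_g$. Let $y_1,\dots,y_s$ be linear coordinates on $T^\perp$, and write $\partial W/\partial y_i=\sum_jm_{ij}y_j$ on $X^{gh}=Y\oplus T^\perp$. Then*
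$$f\xi_g\cdot f'\xi_h=\pm\,ff'\;\tau\;\operatorname{Pf}(\operatorname{Hess}W\,|\,E)\,\det(m_{ij})\;\xi_{gh}.$$
*The Pfaffian is that of the skew form on $E$ induced by $|K|^{-1}\int_C$ and the Hessian of $W$ along $Y$. The scalar $\tau$ is the determinant of (2) in the chosen bases, and the sign is the Koszul sign from Theorem 2.1.*

**Corollary 2.3 (the bigrading proposed in [CH]).** *Let $W=0$ and $t=0$. Give $H^p(X^g,\Lambda^qT_{X^g}\otimes\det N_g)$ the bidegree $(p+\operatorname{age}g,\ q+\operatorname{age}g^{-1})$. Under Theorem 2.1, the cup product respects this bigrading. No Calabi–Yau hypothesis is needed.*

**Corollary 2.4 (the Negron–Schedler conjecture).** *Let $X$ be projective and holomorphic symplectic, and let $G$ preserve the symplectic form. Then there is an isomorphism of graded algebras*
$$HH^*([X/G])\cong H^*_{CR}([X/G],\mathbb C).$$
*Consequently Ruan's hyperkähler resolution conjecture, $H^*(Z,\mathbb C)\cong H^*_{CR}([X/G],\mathbb C)$, holds for every projective symplectic resolution $Z\to X/G$ that is Fourier–Mukai equivalent to $[X/G]$.*

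By [BKR, Cor. 1.3], the last hypothesis holds whenever the resolution is the main component of the $G$-Hilbert scheme. Approaching Ruan's conjecture through Hochschild cohomology was proposed by Ginzburg and Kaledin [GK].

## 3. Preliminaries

### 3.1. Duality

**Lemma 3.1.** *For a quasi-smooth closed immersion $f:Z\to Z'$ with normal bundle $N_f$, there is an isomorphism $f^!\mathcal O\cong\delta N_f$ compatible with base change and composition. If $Z$ is the derived zero locus of a section of a vector bundle, the resulting trace is the Berezin integral on the Koszul complex.*

*Proof.* The complex $f_*\mathcal O$ is perfect, so $f^!\mathcal O$ commutes with base change. Local Koszul complexes show that it is a shifted line bundle.

Deformation to the normal bundle [KR] is a $\mathbb G_m$-equivariant quasi-smooth closed immersion $Z\times\mathbb A^1\to D_{Z/Z'}$, compatible with base change. Its fibres at 1 and 0 are $f$ and the zero section of $N_f$. An equivariant line bundle on $Z\times\mathbb A^1$ is freely generated by its extreme weight space, so its fibres at 1 and 0 are canonically isomorphic. The Koszul complex of the zero section now gives the required isomorphism.

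If $Z$ is the zero locus of a section, so is $Z\times\mathbb A^1\subset D_{Z/Z'}$, equivariantly. This proves the last assertion.

For a composite $Z\to Z'\to Z''$, apply the construction to $Z\times\mathbb A^1\to D_{Z/Z'}\to D_{Z/Z''}$. The discrepancy between the two isomorphisms is a $\mathbb G_m$-invariant unit on $Z\times\mathbb A^1$, so it can be computed at 0. There the maps are a zero section and the inclusion of a subbundle. The discrepancy is therefore pulled back from the classifying stack of a parabolic subgroup, and is a constant. It equals 1 by Fubini's theorem for Berezin integrals. ∎

### 3.2. Mapping schemes

We use the description of mapping spaces by cochain algebras, as in [BN]. Let $B$ be a non-negatively graded commutative dg algebra with finite-dimensional cohomology and $H^0(B)=\mathbb C$. For affine $X$, let $X^B$ represent
$$\Bbbk\mapsto\operatorname{Map}(\mathcal O(X),B\otimes\Bbbk)$$
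on connective algebras $\Bbbk$. For general $X$, glue. This construction is functorial and takes quasi-isomorphisms to equivalences. If $B$ is the cochain algebra of a connected finite complex, $X^B$ is the derived scheme of maps from that complex to $X$.

If $K$ acts on $B$ and $X$, write $X^{B,K}$ for the homotopy fixed locus. Its tangent complex is $M^K$, where the $B\otimes\mathcal O$-module $M$ is the pullback of $T_X$.

If $B$ is finite-dimensional and $B^0=\mathbb C$, there is a strict model. Its structure sheaf is generated by the components of a universal algebra map
$$f\mapsto\hat f\in B\otimes\mathcal O(X^B),\qquad \hat f\equiv f\bmod B^{>0},$$
with differential determined by $d\hat f=0$. In étale coordinates $y^j$, it is free over $\mathcal O_X$ on the components of $\hat y^j-y^j$. Its strict $K$-fixed locus models $X^{B,K}$, since the comparison map is an isomorphism on truncations and on tangent complexes.

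The scheme $L_g$ is the space of $\langle g\rangle$-equivariant maps from a circle on which $g$ acts by rotation through $2\pi/\operatorname{ord}(g)$. The rotation-invariant forms $\mathbb C[\theta]$ model this circle. So
$$L_g\simeq X^{\mathbb C[\theta],\langle g\rangle}=T_{X^g}[-1].$$
This is the HKR equivalence; compare [FPSS]. We normalize the fibre coordinate to be the integral along the path from $x$ to $gx$.

Cochains are always written to the left of functions. Thus the integral of a function $y$ along a path has differential $y(\text{end})-y(\text{start})$.

## 4. A linear model of the pair of pants

### 4.1. Three cochain algebras

Let $D=D_1\cup D_2\cup D_3\subset C$ be the preimage of $\{0,1,\infty\}$. Let $\widetilde C\to\Sigma$ be the real oriented blow-up of $C$ along $D$. Then $P$ is the space of $K$-equivariant maps $\widetilde C\to X$.

On each $\partial_i$, take as base point the direction of vertical approach from the upper half-plane. Identify the three base points through the upper half-plane, and denote them by $*$.

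Near $p\in D$, use a local coordinate $re^{i\phi}$ that is a root of $z$, $1-z$ or $1/z$. Let $\mathcal A$ consist of the smooth forms on $C\setminus D$ that near $D$ are polynomials in $\log r$, $dr/r$ and $d\phi$, with coefficients smooth on $\widetilde C$. Restrict such forms to the boundary by setting $r=\log r=dr/r=0$.

The operator $r\partial_r$ is surjective on $C^\infty[\log r]$, and its kernel consists of the functions of $\phi$. So these forms give a fine resolution of the constant sheaf on $\widetilde C$, compatible with restriction to the boundary.

Let $H$ be the space of holomorphic 1-forms on $C$. Let $\mathcal A^{1,q}(\log D)$ be the smooth $(0,q)$-forms with values in $\Omega_C(D)$. Define a dg subalgebra $B'\subset\mathcal A$ by
$$B'^0=\mathbb C,\qquad B'^1=\overline H\oplus\mathcal A^{1,0}(\log D),\qquad B'^2=\mathcal A^{1,1}(\log D).$$
Its restriction to the circle over $p$ lands in $\mathbb C[\theta_p]$. Here $\theta_p$ is the invariant form with $\oint_p\theta_p=1$ for the boundary orientation.

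Finally, let
$$B=H^*(C)\oplus\bigoplus_{p\in D}\mathbb C\theta_p,\qquad d\theta_p=\varpi,\qquad\theta_p\cdot B^{>0}=0,$$
where $\varpi\in H^2(C)$ has integral 1. This algebra also maps to each $\mathbb C[\theta_p]$.

Define $\kappa:B'\to B$ as follows. In degree 2 it is integration. In degree 1,
$$\kappa(\psi)=[\psi]+\sum_p\Big(\oint_p\psi\Big)\theta_p,$$
where $[\psi]\in H^1(C)$ has the same integrals as $\psi$ against all harmonic 1-forms.

**Lemma 4.1.** *The maps $\mathcal A\leftarrow B'\to B$ are $K$-equivariant quasi-isomorphisms of dg algebras, compatible with restriction to the boundary.*

*Proof.* Stokes' theorem shows that $\kappa$ is a chain map. It is multiplicative because the only nonzero products of 1-forms in $B'$ pair $\overline H$ with $(1,0)$-forms. We have $H^1(B')=\overline H\oplus H^0(\Omega_C(D))$ and $H^2(B')=H^1(\Omega_C(D))=0$. Both maps are therefore quasi-isomorphisms, by the Hodge decomposition and the residue sequence. ∎

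Hence $P\simeq X^{B,K}$, compatibly with the three maps $p_i$ and the HKR equivalences.

Let $B_0$ be the quotient of $B$ by the acyclic ideal spanned by $\varpi$ and $\sum_{p\in D_3}\theta_p$. It is a trivial square-zero extension of $\mathbb C$, and
$$(B_0^1\otimes V)^K=F:=E\oplus T_1\oplus T_2\oplus T^\perp .$$
The last three summands are normalized by integration over $a$, $b$ and $ab$. So over $Y$, the scheme $P$ is the total space of $F[-1]$.

### 4.2. The Jacobian

Let $U$ be a derived scheme of finite type with bounded structure sheaf. Let $\mathbb V$ be a $U$-family of rank $n$ local systems on $\Sigma$ whose monodromy over $U_{\rm red}$ factors through $K$. By Lemma 4.1, $M=R\Gamma(\widetilde C,\mathbb V)$ is a $K$-equivariant $B\otimes\mathcal O_U$-module.

Put $V=M\otimes_B\mathbb C$. The natural map from $V$ to the fibre $\mathbb V_*$ is an equivalence. So is the map from $M\otimes_B\mathbb C[\theta_p]$ to the cohomology of the circle over $p$. Indeed, both assertions are stable under extensions and hold for constant coefficients. On $\widetilde C$, the system $\mathbb V$ is a finite extension of constant systems pushed forward from $U_{\rm red}$.

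Thus $V$ is a vector bundle with a $K$-action, and $T_i,E,F,\tau$ are defined as before. Put
$$\mathcal N=H^1(\Sigma,*;\mathbb V),\qquad\mathcal N_i=H^1(\partial_i,*;\mathbb V).$$
The factorization $M^K\to V^K\to V$, and its analogue on each circle, give exact sequences
$$0\to F\to\mathcal N\to V/V^K\to0,\qquad0\to T_i\to\mathcal N_i\to V/T_i\to0.\tag{3}$$

On the other hand, $\Sigma$ is homotopy equivalent to $\partial_1\vee\partial_2$, so $\mathcal N=\mathcal N_1\oplus\mathcal N_2$. Express the resulting isomorphism $\delta\mathcal N_1\otimes\delta\mathcal N_2\to\delta\mathcal N$ using (3), and cancel $\delta T_1\otimes\delta T_2$. It becomes $u\,\tau$ for a unit $u\in H^0(U,\mathcal O_U)$.

If the monodromy factors through $K$ on all of $U$, then $u=1$. In that case $\mathcal N$ is the bundle of cocycles, and the first sequence in (3) splits
$$0\to V/V^K\to\mathcal N\to H^1(\Sigma,V)\to0,$$
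whose first map is the coboundary. The same holds on each circle. The kernel of $\mathcal N\to T_1\oplus T_2$ is then the middle term of (2), and we recover the definition of $\tau$.

In general, let $\rho_i$ be the inverse of parallel transport along $a$, $b$, $ab$ for $i=1,2,3$. It deforms $g_i$. Put $\widehat\Gamma_i=\det\gamma(\rho_i)$.

**Proposition 4.2.** $u=\widehat\Gamma_3\big/(\widehat\Gamma_1\widehat\Gamma_2)$.

The next two sections prove this.

## 5. A determinant of periods

The following lemma is a version of the Gamma product formula of Loeser–Sabbah [LS] and Terasoma [Te]. We prove the form we need by the classical method of difference equations.

Let $\Bbbk$ be a local Artinian $\mathbb C$-algebra, and let $\mathcal E$ be a rank $n$ bundle on $\mathbb P^1_\Bbbk$. Put $\Omega=\Omega^1(\log\{0,1,\infty\})$. Consider connections $\nabla:\mathcal E\to\mathcal E\otimes\Omega$ whose residues $R_0,R_1,R_\infty$ have eigenvalues in $(-\infty,1)$, $[0,1)$, $(0,\infty)$ respectively, modulo the maximal ideal.

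By Deligne's comparison theorem (see [EV]), the de Rham complex computes the cohomology of $(\Sigma,\partial_3)$ with coefficients in the flat sections. This cohomology lies in degree 1. Integration along $\ell=\{\operatorname{Re}z=\frac12\}$ identifies it with the module of flat sections along $\ell$. Its determinant is
$$\lambda(\mathcal E)=\det R\Gamma(\mathcal E\otimes\Omega)\otimes\det R\Gamma(\mathcal E)^{-1},$$
which does not depend on $\nabla$.

Fix a generator of $\lambda(\mathcal E)$. Fix also an isomorphism $\det\mathcal E\cong\mathcal O(\deg\mathcal E\cdot\infty)$, and let $\mathbf e$ correspond to 1. The section
$$v=z^{-\operatorname{tr}R_0}(1-z)^{-\operatorname{tr}R_1}\,\mathbf e$$
is flat. Integration sends the fixed generator to $\Delta(\nabla)\,v$ for a unit $\Delta(\nabla)\in\Bbbk$.

**Lemma 5.1.** *The following unit is independent of $\nabla$:*
$$\Pi(\nabla)=\Delta(\nabla)\,\frac{\det\Gamma(1-R_0)\,\det\Gamma(1-R_1)}{\det\Gamma(R_\infty)} .$$

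*Proof.* Replacing $\mathcal E$ by $\mathcal E([0])$ replaces $R_0$ by $R_0-1$. The quotient of the two de Rham complexes is a two-term complex with differential $R_0-1$. So $\Delta$ is divided by $\det(R_0-1)$, up to a unit independent of $\nabla$. Similarly, passing to $\mathcal E(-[\infty])$ replaces $R_\infty$ by $R_\infty+1$ and multiplies $\Delta$ by $\det R_\infty$.

Since $\Gamma(s+1)=s\Gamma(s)$, both operations change $\Pi$ by a unit independent of $\nabla$. In particular, we may assume $H^1(\mathcal E)=0$.

Put $\nabla_k=\nabla-k\,dz/z$ for $k\ge1$. Multiplication by $z^{-k}$ identifies $(\mathcal E,\nabla_k)$ with $(\mathcal E(k[0]-k[\infty]),\nabla)$. Hence $\Pi(\nabla_k)=c_k\Pi(\nabla)$ with $c_k$ independent of $\nabla$. It suffices to show that $\Pi(\nabla_k)$ converges to a unit independent of $\nabla$.

Choose $\psi_1,\dots,\psi_n\in H^0(\mathcal E\otimes\Omega)$ whose residues at 1 form a basis of the fibre. They span a complement to $H^0(\mathcal E)\,dz/z$. Let $m=\operatorname{rk}H^0(\mathcal E)=n+\deg\mathcal E$. Since $\nabla_k/k\to-dz/z$, the fixed generator corresponds to
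$$c\,k^{-m}(1+o(1))\;[\psi_1]\wedge\dots\wedge[\psi_n]$$
in the determinant of the cohomology of $\nabla_k$. Here $c$ is a unit independent of $\nabla$.

Express the $\psi_j$ in a $\nabla$-flat frame with determinant $v$. No two eigenvalues of $R_1$ differ by a nonzero integer, so the resulting matrix of forms is
$$\Psi=\Psi_0\,(1-z)^{R_1}\big(1+O(1-z)\big)\frac{dz}{1-z}$$
near 1. By the definition of $v$, the unit $\det\Psi_0$ is independent of $\nabla$.

The period matrix of $\nabla_k$ is $\int_\ell z^{-k}\Psi$. Deform $\ell$ to the contour formed by the circle $|1-z|=1/k$ and the two sides of $[1+1/k,\infty)$. Substitute $z=1-w/k$. The matrix $\Psi$ has moderate growth at infinity, so dominated convergence and Hankel's formula give
$$k^{R_1}\Psi_0^{-1}\int_\ell z^{-k}\Psi\ \longrightarrow\ \pm\int e^w\,w^{R_1-1}dw=\pm2\pi i\,\Gamma(1-R_1)^{-1}.$$
Thus $k^{m+\operatorname{tr}R_1}\Delta(\nabla_k)\det\Gamma(1-R_1)$ converges to a unit independent of $\nabla$.

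Finally, the traces of the three residues sum to $-\deg\mathcal E$. Stirling's formula therefore gives
$$\frac{\det\Gamma(1-R_0+k)}{\det\Gamma(R_\infty+k)}=k^{m+\operatorname{tr}R_1}(1+o(1)).$$
Stirling's formula is locally uniform, so it applies over $\Bbbk$ by holomorphic functional calculus. This proves the lemma. ∎

## 6. Proof of Proposition 4.2

### Step 0. Reduction to Artinian bases

Both sides commute with base change. They are therefore pulled back from the formal completion of $[GL_n^2/GL_n]$ along the closed orbit of a representation $V$ of $K$. Functions on this formal stack are invariant functions on the completion of a smooth affine variety along the orbit. They are determined by their values on local Artinian algebras $(\Bbbk,\mathfrak m)$. So we may take $U=\operatorname{Spec}\Bbbk$.

By Lemma 4.1 and the Goldman–Millson equivalence theorem [GM], $\mathbb V$ is given by a flat connection
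$$\nabla=d+\Theta''+\Theta',\qquad\Theta''+\Theta'\in(B'^1\otimes\operatorname{End}V\otimes\mathfrak m)^K.$$
Here $\Theta''$ is antiholomorphic and $\Theta'$ has type $(1,0)$. We omit the factor $\otimes\Bbbk$ from the notation. The module $M$ is $B\otimes V$ with differential $d+\kappa(\Theta''+\Theta')$.

Fix bases over $\mathbb C$. Then (3) gives generators $\epsilon$ of $\det\mathcal N$ and $\epsilon_i$ of $\det\mathcal N_i$. Up to constants, these are the generators defined by the terms of the finite complexes
$$\operatorname{fib}\big((B\otimes V)^K\to V\big),\qquad\operatorname{fib}\big((\mathbb C[\theta]\otimes V)^{g_i}\to V\big).$$

Put $\mathcal N_0=H^1(\Sigma,\partial_3;\mathbb V)=\ker(\mathcal N\to\mathcal N_3)$. Then $\epsilon=\epsilon_0\epsilon_3$, where $\epsilon_0$ is defined by the terms of
$$\operatorname{fib}\Big((B\otimes V)^K\to\big(\textstyle\prod_{p\in D_3}\mathbb C[\theta_p]\otimes V\big)^K\Big).\tag{4}$$

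Identify $\mathcal N_1,\mathcal N_2,\mathcal N_3,\mathcal N_0$ with $\mathbb V_*$ by evaluating a cocycle $c$ on $a,b,ab,b$ respectively. On $\mathcal N_0$ this is, up to sign, integration along $\ell$. Since $c(ab)=c(a)+\rho_1c(b)$, the change from $(c(a),c(b))$ to $(c(ab),c(b))$ is unipotent.

Write $\doteq$ for equality up to a unit that may depend on $\Theta''$ but not on $\Theta'$. We have shown that
$$u\doteq\frac{\epsilon_1\epsilon_2}{\epsilon_0\epsilon_3}.\tag{5}$$

### Step 1. The boundary circles

The operator $\bar\partial+\Theta''$ defines an equivariant holomorphic bundle $\mathcal V$ on $C$. Let $\mathcal E$ be the $K$-invariant part of the direct image of $\mathcal V(-D_3)$ on $\mathbb P^1$. It depends only on $\Theta''$.

The connection $\nabla$ induces a logarithmic connection on $\mathcal E$. The matrices
$$\Lambda_1=R_0,\qquad\Lambda_2=R_1,\qquad\Lambda_3=1-R_\infty$$
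have eigenvalues in $[0,1)$, and $\rho_i$ is conjugate to $e^{2\pi i\Lambda_i}$.

On the boundary the connection has constant coefficients. So $\rho_i=g_ie^{x}$ with $x$ nilpotent and commuting with $g_i$. Evaluation on the loop sends $\xi\in T_i$ to $\int_0^1e^{sx}\xi\,ds$. It sends a vector $w$ in the invariant complement of $T_i$ to $(\rho_i-1)w$.

Let $v_i$ be a fixed generator of $\det V$, placed at the base point on $\partial_i$. Then
$$\epsilon_i\doteq\det\Big(\frac{e^x-1}{x}\,\Big|\,T_i\Big)\det(\rho_i-1\,|\,V/T_i)\;v_i .$$
Euler's reflection formula turns this into
$$\epsilon_i\doteq\frac{e^{\pi i\operatorname{tr}\Lambda_i}}{\widehat\Gamma_i\,\det\Gamma(1-\Lambda_i)}\;v_i .\tag{6}$$

### Step 2. The interior

Filter $B'$ and $B$ by holomorphic form degree, placing $H$, the $\theta_p$ and $\varpi$ in the first step. The map $\kappa$ is a filtered quasi-isomorphism. So is the inclusion of $B'$ in the full logarithmic Dolbeault complex. Both remain so after twisting by $\nabla$.

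Hence (4) is filtered quasi-isomorphic to the de Rham complex of $\mathcal E$. On graded pieces, the differentials and the comparison maps involve only $\Theta''$. Therefore $\epsilon_0$ corresponds to a generator of $\lambda(\mathcal E)$ that is independent of $\Theta'$. Lemma 5.1 gives
$$\epsilon_0\doteq\frac{\det\Gamma(1-\Lambda_3)}{\det\Gamma(1-\Lambda_1)\det\Gamma(1-\Lambda_2)}\;v.\tag{7}$$

It remains to compare $v$ with the $v_i$. On $C$, the section $\mathbf e$ is a meromorphic section of $\det\mathcal V$. Its orders and leading coefficients along $D$ are independent of $\Theta'$. The arguments of $(z,1-z)$ at the three base points are $(\frac\pi2,0)$, $(0,-\frac\pi2)$ and $(\frac\pi2,-\frac\pi2)$. Since $\log r$ restricts to zero,
$$v_1\doteq e^{\frac{\pi i}2\operatorname{tr}\Lambda_1}v,\qquad v_2\doteq e^{-\frac{\pi i}2\operatorname{tr}\Lambda_2}v,\qquad v_3\doteq e^{\frac{\pi i}2(\operatorname{tr}\Lambda_1-\operatorname{tr}\Lambda_2)}v .$$
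Thus $v_1v_2\doteq vv_3$. Moreover $\operatorname{tr}\Lambda_1+\operatorname{tr}\Lambda_2-\operatorname{tr}\Lambda_3=-n-\deg\mathcal E$ is constant.

Substituting (6) and (7) in (5), we find that
$$u\,\widehat\Gamma_1\widehat\Gamma_2/\widehat\Gamma_3\quad\text{is independent of }\Theta'.\tag{8}$$

### Step 3. The antiholomorphic part

The connection $d+\Theta''$ is itself flat. By (8) we may assume $\Theta'=0$. Then all $\widehat\Gamma_i$ equal 1, and we must prove $u=1$.

Consider the complex conjugate local system, over $\overline\Bbbk$. Its connection form $\overline{\Theta''}$ is holomorphic. By (8), its value of $u$ equals that of the trivial deformation, which is 1.

Conjugating back, we see that $u=1$ for $d+\Theta''$ if $u$ is computed with the conjugate model $\mathcal A\leftarrow\overline{B'}\to B$. Here $B$ has its evident real structure. The two models agree on the boundary. So it suffices to show that they give the same generator $\epsilon$.

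Let $Z\subset(B^1\otimes V)^K$ be the module of cocycles for $d+\Theta''$, so that $\mathcal N=(Z\oplus V)/V^K$. The module $Z$ is free over $\Bbbk$, and $Z_0=(\overline H\otimes V)^K$ is a direct summand. The two models give two lifts $j,j'$ of $Z$ to closed forms in $(\mathcal A^1\otimes V)^K$. Both are the identity on $Z_0$.

Both lifts are surjective on cohomology. So there are $\Bbbk$-linear maps $T:Z\to Z$ and $f:Z\to(\mathcal A^0\otimes V)^K$ with
$$j\psi=j'T\psi+\nabla f(\psi),\qquad T|_{Z_0}=\mathrm{id},\qquad f|_{Z_0}=0 .$$
The two presentations of $\mathcal N$ differ by $(\psi,w)\mapsto(T\psi,\ w\pm f(\psi)(*))$, which has determinant $\det T$.

Consider the functionals $\psi\mapsto\oint_p\psi$ for $p\in D$, and $\psi\mapsto\int\psi\wedge\bar\eta$ for $\bar\eta\in\overline H$. They take the same values on both lifts, and their common kernel on $Z$ is $Z_0$.

They also vanish on every form $\nabla f$. For the first family, this holds because $\Theta''$ restricts to zero on the boundary. For the second, it follows from Stokes' theorem and $\Theta''\wedge\bar\eta=0$.

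Hence $T$ is the identity on both $Z_0$ and $Z/Z_0$, and $\det T=1$. ∎

## 7. Proof of Theorem 2.1

The map in the theorem is bijective and $G$-equivariant by construction. We check multiplicativity one component $Y$ at a time.

**Removing the Jacobian.** Apply §4.2 to $U=P$, with $\mathbb V$ the pullback of $T_X$ under the universal map. Then $\mathcal N$ is the normal bundle of $P\to X$, and $\mathcal N_i$ is the pullback of the normal bundle of $L_{g_i}\to X$. The sequences (3) are those of the factorizations
$$P\to Y\to X,\qquad L_{g_i}\to X^{g_i}\to X .$$
Also $\widehat\Gamma_i=p_i^*\widehat\Gamma_{g_i}$.

By adjunction, a class in $HH_g$ is a cohomology class of $e^!\mathcal O_X$, twisted by $-tS_g$. By Lemma 3.1, $\mathrm{HKR}(\alpha)$ is thus a density $\alpha(x_1)$ on $T_{X^g}[-1]$ with values in $\delta N_g$. It is characterized by
$$\int\alpha(x_1)\varphi(x_1)=(\alpha\varphi)(0).$$

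Again by Lemma 3.1, the external product of two such densities is formed using $\delta\mathcal N_1\otimes\delta\mathcal N_2\cong\delta\mathcal N$, which is $u\tau$. The trace of $P\to X$ is the Berezin integral along $F[-1]$, followed by $\operatorname{tr}_{Y/X}$.

Proposition 4.2 says that $\widehat\Gamma_1\widehat\Gamma_2u=\widehat\Gamma_3$. So by (1), the product of $\widehat\Gamma_g\mathrm{HKR}(\alpha)$ and $\widehat\Gamma_h\mathrm{HKR}(\beta)$ is $\widehat\Gamma_{gh}$ times the functional
$$\varphi\ \longmapsto\ \operatorname{tr}_{Y/X}\int_{F[-1]}\tau\,\alpha(x_1)\,\beta(x_2)\;e^{-tW_\Sigma}\,\varphi(x_3).\tag{9}$$

**Evaluating the integral.** In the strict model of $X^{B,K}$, the coordinates of degree $-1$ are $A\in E$ and $x_i\in T_i$. For a $K$-invariant local function $f$ on $X$, let $f_\Sigma$ be $|K|^{-1}$ times the coefficient of $\varpi$ in $\hat f$. For $f=W$ this is the function $W_\Sigma$ of §2.1.

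Since $d\hat f=0$ and $\partial\Sigma=ab-a-b$, we have
$$d(f_\Sigma)=df(x_1+x_2-x_3).$$
Tensor with $\mathcal R$. The map $f\mapsto\hat f$ is multiplicative, so $f\mapsto f_\Sigma-\frac12\nabla^2f(A^2)$ is a derivation. Thus
$$f_\Sigma=df(\zeta)+\tfrac12\nabla^2f(A^2),$$
where $\zeta\in T_Y$ is a coordinate of degree $-2$. Comparing the two formulas gives
$$d\zeta=\pi(x_1+x_2-x_3)-\tfrac12\mathrm{at}(A^2).$$

Write $x_3=\pi x_3+x^\perp$. The model is freely generated by $\zeta$ and $d\zeta$ over the algebra of functions of $(A,x_1,x_2,x^\perp)$, which is the algebra of $F[-1]$. Setting $\zeta=d\zeta=0$ is therefore a homotopy inverse to the inclusion of that algebra. It makes the substitutions
$$\pi x_3=\pi x_1+\pi x_2-\tfrac12\mathrm{at}(A^2),\qquad W_\Sigma=\tfrac12\nabla^2W(A^2).$$
By Taylor's formula,
$$e^{-tW_\Sigma}\varphi(x_3)=(e^{Q}\varphi)(\pi x_1+\pi x_2+x^\perp).$$

Now integrate in (9).

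* The integrals over $x_1$ and $x_2$ apply the operators $\iota^*\alpha$ and $\iota^*\beta$.
* The integral over $A$ replaces $e^Q$ by $\operatorname{Pf}_{g,h}$.
* The integral over $x^\perp$ applies the top exterior power of $T^\perp$.

The result is then evaluated on the zero section. These are identities between maps of complexes of sheaves on $Y$, so they hold on hypercohomology.

Finally, $\operatorname{tr}_{Y/X}=\operatorname{tr}_{X^{gh}/X}\circ\operatorname{tr}_{Y/X^{gh}}$. Hence (9) equals $\mathrm{HKR}\big(\iota_*\tau(\iota^*\alpha\cdot\iota^*\beta\cdot\operatorname{Pf}_{g,h})\big)$. Summing over $Y$ proves the theorem. ∎

## 8. Proofs of the corollaries

Put $c_g=\operatorname{rk}N_g$, $2r=\operatorname{rk}E$ and $s=\operatorname{rk}T^\perp$. From (2),
$$r+s=\tfrac12(c_g+c_h-c_{gh}).\tag{10}$$

### Proof of Corollary 2.2

The critical points of $W$ on each fixed locus are critical points of $W$ on $X$, so they are isolated. After setting $t=1$, each complex $PV$ therefore resolves the corresponding Jacobian ring.

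The fixed loci are affine, so $\widehat\Gamma_g=1$. The flat connection gives $\mathrm{at}=0$, so $\operatorname{Pf}_{g,h}$ is the stated Pfaffian.

It remains to compute $\iota_*$. The matrix $(m_{ij})$ defines a map from the Koszul complex of $(\partial W/\partial y_i)$ to the Koszul resolution of $\mathcal O_Y$ on $X^{gh}$. Both complexes are self-dual. The transpose is thus a chain map from that resolution to $PV_{X^{gh}}$. It sends the top generator to $\partial_{y_1}\cdots\partial_{y_s}$, and sends 1 to $\pm\det(m_{ij})$. The Grothendieck trace is evaluation at 1. So $\iota_*f=\pm\det(m_{ij})\tilde f$ for any extension $\tilde f$ of $f$. ∎

**The case $h=g^{-1}$.** Here $C=\mathbb P^1$, $E=0$ and $\tau=\pm\det(1-g\,|\,N_g)$. The transformation law for residues gives
$$\operatorname{Res}_W(f\xi_g\cdot f'\xi_{g^{-1}})=\pm\det(1-g\,|\,N_g)\,\operatorname{Res}_{W|X^g}(ff').$$
So the pairing between inverse sectors is a nonzero multiple of the residue pairing of $W|_{X^g}$, as expected in [HLL, §3.3].

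### Proof of Corollary 2.3

The Hodge decomposition of $C$ gives $E=E^{1,0}\oplus E^{0,1}$. Both summands are isotropic for $Q$, so the Pfaffian vanishes unless both have rank $r$.

By the Chevalley–Weil formula (see [FG, §1]), the two ranks are
$$\operatorname{age}g+\operatorname{age}h+\operatorname{age}(gh)^{-1}-\operatorname{rk}N_Y$$
and the same expression with all three elements inverted. A nonzero contribution from $Y$ therefore forces
$$\operatorname{age}g+\operatorname{age}h-\operatorname{age}gh=r+s,$$
and the same equation for the inverses. The Pfaffian raises $(p,q)$ by $(r,r)$, and $\iota_*$ raises it by $(s,s)$. So the bidegrees add. ∎

### Proof of Corollary 2.4

We compare $\star$ with the Fantechi–Göttsche product on $\bigoplus_gH^{*-c_g}(X^g,\mathbb C)$, whose invariant part is the Chen–Ruan ring [FG]. That product restricts to $Y$, multiplies by the top Chern class of $E^{0,1}$, and pushes forward.

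By (10), a factor $\lambda^{r+s}$ with $\lambda$ a fixed constant can be removed by rescaling the $g$-sector by $\lambda^{c_g/2}$. Since $s$ is even, this covers the signs $(\pm1)^r$, and the powers of $2\pi i$ between Hodge and Betti normalizations. We ignore such factors.

**Restriction and Gysin maps.** The symplectic form $\sigma$ identifies tangent and cotangent bundles on every fixed locus. By Hodge theory, polyvector cohomology becomes ordinary cohomology, and $\iota^*$ becomes restriction.

Trivialize $\delta N_{g_i}$, $\delta N_Y$ and $\delta T^\perp$ by their symplectic volume elements. Then $\iota_*$ is $(-1)^{s/2}$ times the usual Gysin map. Indeed, for a symplectic pair $p,q$ in $T^\perp$, the volume elements give $p^*q^*pq$. The usual Gysin map uses $(p^*p)(q^*q)=-p^*q^*pq$.

**The Pfaffian.** The form $\sigma$ and $|K|^{-1}\int_C$ define a symmetric form $\langle\,,\rangle$ on $E$, which makes $E^{1,0}$ dual to $E^{0,1}$. Trivialize $\delta E$ by $\prod_ke_ke_k'$, for dual bases $e_k$ of $E^{0,1}$ and $e'_k$ of $E^{1,0}$.

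The class $\sigma(\mathrm{at}(-,-),-)$ is totally symmetric [Ka]. Hence $Q$ becomes, up to sign, the Atiyah class of $E^{0,1}$. Its Pfaffian is the determinant of that Atiyah class, which is $c_r(E^{0,1})$.

So $\star$ is the Fantechi–Göttsche product multiplied by $(-1)^{s/2}\tau$, where $\tau$ is now a scalar. We compute this scalar at a point of $Y$.

**The phase of $\tau$.** Choose a $K$-invariant quaternionic structure $J$ on $V$, compatible with $\sigma$ and satisfying $\sigma(w,Jw)>0$ for $w\ne0$. The determinant line of a quaternionic vector space has a canonical positive ray, spanned by $\prod_kw_k\wedge Jw_k$. Exact sequences preserve these rays, and the symplectic volume elements are positive.

The complex (2) is quaternionic. On $E$, the map $J$ exchanges the two Hodge summands. By the Riemann bilinear relations, $\langle e,Je\rangle$ is $\pm i$ times a positive definite Hermitian form on $E^{0,1}$, with a fixed sign. Hence $\tau\in(\pm i)^r\,\mathbb R_{>0}$, and
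$$(-1)^{s/2}\tau=(\pm i)^{r+s}|\tau| .$$
The phase is therefore removable.

**The modulus of $\tau$.** Put $d_g=\det(1-g\,|\,N_g)>0$. On $N_g\oplus N_h$, consider the pairing
$$\sigma\big(w_1,(1-g^{-1})w_1'\big)+\sigma\big(w_2,(h-1)w_2'\big).\tag{11}$$
Its determinant is $d_gd_h$. With respect to (11), and $\sigma$ on the end terms, the dual of (2) is, up to sign,
$$0\to T^\perp\xrightarrow{\ \mathrm{diag}\ }N_g\oplus N_h\xrightarrow{\ g^{-1}c(ab)\ }N_Y\to0 .$$
Its cohomology is again $E$. Let $\tau'$ be its determinant.

If $c'(ab)=0$, the cup product of the classes $c,c'\in E$ is
$$\pm\big[\sigma(c(a),gc'(b))-\sigma(w_1,c'(a))-\sigma(w_2,c'(b))\big].$$
Using $gc'(b)=-c'(a)$, this equals (11) up to sign. So (11) induces $\pm\langle\,,\rangle$ on $E$, and $|\tau\tau'|=d_gd_h$.

Both $\tau$ and $\tau'$ are computed from the same subquotients $T^\perp,E,N_{gh},T^\perp$ of $N_g\oplus N_h$. The subquotient $N_{gh}$ is identified through the diagonal for $\tau$, and through $c(ab)=(gh-1)w$ for $\tau'$. Since $\det g=1$, this gives $|\tau'|=d_{gh}|\tau|$. Therefore
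$$|\tau|=\sqrt{d_gd_h/d_{gh}} .$$
Rescaling the $g$-sector by $\sqrt{d_g}$ removes this factor. The same normalization was found for the associated graded ring in [NS].

All the rescalings are invariant under conjugation. We obtain a $G$-equivariant isomorphism with the Fantechi–Göttsche ring, and taking invariants proves the first assertion.

For the second, apply the first to $Z$ with the trivial group, and use the invariance of the Hochschild cohomology ring under Fourier–Mukai equivalences:
$$H^*(Z,\mathbb C)\cong HH^*(Z)\cong HH^*([X/G])\cong H^*_{CR}([X/G],\mathbb C).\qquad∎$$
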